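\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sN}{\mathsf N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\n}{\nabla}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Grain boundaries]{Absence of grain boundaries in the ground states of a model involving short-range and long-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider surface tension competing with a screened or unscreened Coulomb repulsion in $\R^3$, at volume fraction one half. We prove that minimizers have no grain boundaries, whatever the boundary conditions: in a ball of radius $R$, they are locally close to periodic lamellae outside a set of volume $O(R^{2-\delta})$. In a large smooth container of any shape, the minimal energy has no surface term. In contrast, for every twist angle we obtain a doubly periodic, bicontinuous equilibrium pattern which joins two lamellar grains.
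\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the ground states in $\R^3$ of the energy
\[
\mathcal P_\gamma(\Omega)=|\de\Omega|+\gamma\int_\Omega\int_\Omega G_\kappa(|x-y|)\,dxdy,\qquad G_\kappa(r)=\frac{e^{-\kappa r}}r,
\]
with $\gamma>0$ and $\kappa\ge0$. For $\kappa=0$ one adds a neutralizing background and obtains the sharp interface Ohta--Kawasaki model of diblock copolymers \cite{OK}. For $\kappa>0$, Fall \cite{Fall} constructed periodic stationary sets near lamellae and near lattices of cylinders or balls.

The basic question about minimizers is how close to periodic they are. Alberti, Choksi and Otto \cite{ACO} proved, for $\kappa=0$, that their energy is uniformly distributed up to errors of surface order. Daneri and Runa \cite{DR} obtained exact lamellae for a class of isotropic power law kernels. Recently Reggiani \cite{R1,R2} proved that, at volume fraction one half, periodic lamellae are the only minimizers in tori and cubes whose size fits the optimal period.

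A general container, or general boundary data, fit no lamellar pattern. One may then expect a polycrystal, made of lamellar grains separated by walls whose energy is proportional to their area. Such \emph{grain boundaries} are observed in block copolymers \cite{TAHH}. Our aim is to show that they exist as equilibria, but never occur in minimizers.

We describe $\Omega$ by $u=2\cdot1_\Omega-1$, and we denote its perimeter measure by $P_u$. We put
\[
\sD v=(\n v,\kappa v),\qquad \sD^*b=-\dv\hat b+\kappa b_4\quad\textrm{for } b=(\hat b,b_4)\in\R^3\times\R .
\]
At the chemical potential for which the two phases are symmetric, the energy in an open set $U$ becomes
\begin{equation}\label{energy}
P_u(U)+\pi\gamma\int_U|\sD v|^2,\qquad\textrm{where}\quad -\Delta v+\kappa^2v=u .
\end{equation}
\emph{Equilibrium patterns} are the solutions of the Euler--Lagrange equation $H_{\de\Omega}+4\pi\gamma v=0$ on $\de\Omega$.

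We assume throughout that $2\pi\gamma>\kappa^3$. This is the whole range in which lamellae have a finite optimal width $h$, see \cite{R1}. After a dilation we may take $h=1$. This normalization, and the energy density $e_0$ of optimal lamellae, are given by
\begin{equation}\label{norm}
2\pi\gamma\,\frac{\sinh\kappa-\kappa}{\kappa^3(1+\cosh\kappa)}=1,\qquad e_0=\pi\gamma\,\frac{\tanh^2(\kappa/2)}{\kappa^2},
\end{equation}
with the limiting values when $\kappa=0$. We let $s(t)=\sgn\cos(\pi t)$, and we call \emph{lamellar} the functions $s(n\cdot x+t)$ with $|n|=1$ and $t\in\R$. For $r\ge1$ and $\eta>0$, the \emph{defect set} of $u$ is
\[
\cD_{r,\eta}(u)=\Big\{x\,:\,\int_{B_r(x)}|u-\bar u|>\eta\ \textrm{ for every lamellar }\bar u\Big\}.
\]
A grain boundary crossing $B_R$ produces defects of volume of order $R^2$.

Let $u\in BV_{loc}(U;\{\pm1\})$ and let $v\in H^1_{loc}(U)$ solve the equation in \eqref{energy}. We say that $(u,v)$ is a \emph{minimizer in $U$} if
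\begin{equation}\label{min}
P_u(K)+\pi\gamma\int_K|\sD v|^2\le P_{u'}(K)+\pi\gamma\int_K|\sD v+\beta|^2
\end{equation}
whenever $u'\in BV_{loc}(U;\{\pm1\})$ and $\beta\in L^2$ are such that $u'-u$ and $\beta$ are supported in a compact set $K\subset U$, and $\sD^*\beta=u'-u$. This is the flux formulation of \cite{ACO}. Since $\sD v$ has least norm among all fluxes, minimizers with Neumann, Dirichlet or periodic conditions satisfy \eqref{min}. For $\kappa>0$, so do the sets which minimize $\mathcal P_\gamma(\Omega)-4\pi\gamma\kappa^{-2}|\Omega|$ with arbitrary data prescribed outside $U$.

We can now state the first result.

\begin{Theorem}\label{th:local}
There is an absolute constant $\delta>0$ with the following property. Let $(u,v)$ be a minimizer in $B_{2R}$ with $|\sD v|\le M$. Then, for $1\le r\le R$ and $\eta>0$,
\[
|\cD_{r,\eta}(u)\cap B_R|\le C R^{2-\delta},
\]
where $C$ depends only on $\kappa,M,r$ and $\eta$.
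\end{Theorem}

For $\kappa>0$, the bound on $\sD v$ holds away from the boundary in all the examples above, because $|v|\le\kappa^{-2}$. For $\kappa=0$ and minimizers in cubes, it follows from \cite{ACO} and interior estimates.

The unit neighborhood of $\cD_{r,\eta}$ lies in $\cD_{r+1,\eta}$. Hence, among the lines of a given direction which cross $B_R$, only a fraction $O(R^{-\delta})$ meet a defect there. In this sense a minimizer is a single grain, whose layers may bend. The proof bounds the local excess energy itself by $CR^{2-\delta}$, see Proposition \ref{prop:decay}.

We turn next to containers. Let $\cO\subset\R^3$ be a bounded, connected, smooth domain and let $U=L\cO$. For $u\in BV(U;\{\pm1\})$ with $\int_Uu=0$, we let $\cE_U(u)$ be the energy \eqref{energy}, where $\de_\nu v=0$ on $\de U$.

\begin{Theorem}\label{th:container}
There is an absolute constant $\delta>0$ such that, for every $\cO$ and all large $L$,
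\[
-CL\le\min\cE_{L\cO}-e_0|\cO|L^3\le CL^{2-\delta},
\]
with $C=C(\kappa,\cO)$. Moreover, for every minimizer $u$, the points of $\cD_{r,\eta}(u)$ at distance larger than $r+12$ from $\de U$ have total volume at most $C(\kappa,\cO,r,\eta)L^{2-\delta}$.
\end{Theorem}

Thus the term of order $L^2$ vanishes for every shape. A single lamellar crystal does pay an amount of order $L^2$, see Section \ref{ss:remark}.

Our last result shows that minimality cannot be replaced by stationarity in Theorem \ref{th:local}. For $\theta\in(0,\pi/2]$, we define
\[
n_\pm=\Big(\cos\frac\theta2,\pm\sin\frac\theta2,0\Big),\qquad \mathbf a_1=\frac{e_1}{\cos(\theta/2)},\qquad \mathbf a_2=\frac{e_2}{\sin(\theta/2)},
\]
and $\cW_\pm=\{s(n_\pm\cdot x+t):t\in\R\}$.

\begin{Theorem}\label{th:twist}
For every $\theta\in(0,\pi/2]$ there exists an equilibrium pattern $u$ in $\R^3$, with $C^{2,\alpha}$ interface and $u(\cdot+\mathbf a_i)=-u$ for $i=1,2$, such that:
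\begin{itemize}
\item[(i)] the $L^1_{loc}$ distance from $u(\cdot+ke_3)$ to $\cW_\pm$ tends to zero as $k\to\pm\infty$;
\item[(ii)] each phase has a connected component which contains all the points of that phase with $|x_3|$ large;
\item[(iii)] $u$ minimizes the energy per period among perturbations of bounded height with the same symmetry, but it is not a minimizer in large balls.
\end{itemize}
\end{Theorem}

These patterns correspond to the twist boundaries which were modelled in \cite{TAHH} by Scherk's doubly periodic surface. No small parameter is involved. We do not determine their genus. We also make no attempt to optimize $\delta$, and our results do not cover other volume fractions.

We close by indicating the origin of the tools. The kernel $N$ below, and the splitting of the excess energy into two nonnegative terms on a torus, are due to Reggiani \cite{R1}. We localize this splitting and prove a quantitative form of its equality case. Cutting and pasting fluxes goes back to \cite{ACO}.

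The idea of replacing a symmetric tilt wall by focal conic domains over an iterated packing of discs comes from the physics of smectics \cite{Bidaux,KL}. We take the use of Lorentz transformations from \cite{ACMK}. In the same spirit, De Lellis \cite{DL} showed that one-dimensional walls are not optimal for the Aviles--Giga functional in $\R^3$, although they are in the plane \cite{JK}. Here these ideas are turned into a surgery which joins any two lamellar patterns across any plane, and which can be performed inside an unknown minimizer. Theorem \ref{th:twist} uses the variational method for heteroclinic solutions, as in \cite{ABG}. Small amplitude tilt boundaries for the Swift--Hohenberg equation were found in \cite{HS}.

\section{Preliminary and notations}

We put $g=\pi\gamma$, $c_0=1/\cosh(\kappa/2)$ and
\[
\sC=c_0\cos\big(\tfrac12\sqrt{-\Delta}\big),\qquad \sN=(1-\sC^2)(\kappa^2-\Delta)^{-1}.
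\]
The operator $\sC$ has norm at most $1$ on every $H^\sigma(\R^3)$. It has range $1/2$, by finite speed of propagation for the wave equation. We have $\sC1=c_0$. Since $s(t+1)=-s(t)$, d'Alembert's formula gives $\sC\bar u=0$ for every lamellar $\bar u$.

An elementary integration gives
\begin{equation}\label{Nwave}
\sN=\int_0^1k(t)\,\frac{\sin(t\sqrt{-\Delta})}{\sqrt{-\Delta}}\,dt,\qquad k(t)=\frac{\cosh(\kappa(1-t))}{1+\cosh\kappa}.
\end{equation}
Hence $\sN$ is the convolution with $N(y)=\frac{k(|y|)}{4\pi|y|}1_{B_1}(y)$. By \eqref{norm}, $g\int N=e_0$ and $g\int|y|N=1$. We define
\[
Z(y)=\frac{g\,y}{2\pi|y|^3}\int_{\{|y'|>|y|\}}N(y')\,dy',\qquad X_u(x)=\int_{B_1}Z(y)\,u(x+y)\,dy .
\]
Then $c(1-|y|)\le|Z(y)|\le C|y|^{-2}$ in $B_1$, and $\int|Z\cdot\nu|=1$ for every unit vector $\nu$. The field $X_u$ is continuous, $\dv X_u=2g\sN u-2e_0u$, and
\begin{equation}\label{Xstab}
|X_u(x)-X_{u'}(x)|\le C\|u-u'\|_{L^1(B_1(x))}^{1/3}.
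\end{equation}

Let $\nu$ be the normal to the reduced boundary pointing into $\{u=1\}$, so that $\n u=2\nu P_u$. We have
\begin{equation}\label{flat}
1-X_u(x)\cdot\nu=\int_{B_1}|Z(y)\cdot\nu|\,\big|u(x+y)-\sgn(y\cdot\nu)\big|\,dy\in[0,2].
\end{equation}
By the product rule and $u^2=1$, the nonnegative measure $\alpha_u:=(1-X_u\cdot\nu)P_u$ satisfies
\begin{equation}\label{ident}
\alpha_u=P_u-e_0+g\,u\,\sN u-\tfrac12\dv(uX_u).
\end{equation}
For $b\in L^2_{loc}(\R^3;\R^4)$, we define the \emph{excess}
\[
\mu_{u,b}=\alpha_u+g|b|^2dx .
\]
We say that $(u,b)$ is \emph{balanced} if $\sD^*b=\sC u$. This is the case when $b=\sC\sD v$, with $v$ as in \eqref{energy}. If $\bar u$ is lamellar, then $(\bar u,0)$ is balanced and has no excess.

\begin{Lemma}\label{lem:comp}
Let $(u,v)$ be a minimizer in $U$ with $|\sD v|\le M$, and let $b=\sC\sD v$. Let $A\subset U$ be bounded and open, with $\dist(A,\de U)>2$.
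\begin{itemize}
\item[(i)] For every closed unit cube $K\subset A$, we have $P_u(K)+\|b\|_{L^2(K)}\le C(1+M)$.
\item[(ii)] If $(u',b')$ is balanced and coincides with $(u,b)$ outside $\{x\in A:\dist(x,\de A)\ge2\}$, then $\mu_{u,b}(A)\le\mu_{u',b'}(A)$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) The bound on $b$ follows from the properties of $\sC$. For the perimeter, we replace $u$ in $K$ by a pattern $u'$ with the same mean and one flat interface. We then use \eqref{min} with $\beta=(1_K\n p,0)$, where $-\Delta p=u'-u$ in $K$ with Neumann conditions.

(ii) Let $w=u'-u$ and $\beta'=b'-b$, so that $\sD^*\beta'=\sC w$. The field $\beta=\sC\beta'+\sD\sN w$ has compact support in $A$, and $\sD^*\beta=w$. Expanding the square, we get
\[
\|\beta\|^2=\|\sC\beta'\|^2+\langle\sD^*\beta',\sN\sD^*\beta'\rangle+\langle w,\sN w\rangle\le\|\beta'\|^2+\langle w,\sN w\rangle .
\]
Here we used that, in Fourier variables, the middle term is at most $\langle\beta',(1-\sC^2)\beta'\rangle$. Since $v=\sC^2v+\sN u$ in $A$, we also have
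\[
\langle\sD v,\beta\rangle=\langle v,w\rangle=\langle b,\beta'\rangle+\langle\sN u,w\rangle .
\]
Together with \eqref{ident}, this gives
\[
\mu_{u',b'}(A)-\mu_{u,b}(A)\ge P_{u'}(A)-P_u(A)+g\big(2\langle\sD v,\beta\rangle+\|\beta\|^2\big),
\]
which is nonnegative by \eqref{min}.
\end{proof}

\section{Patterns with small excess}

\subsection{Rigidity}
The next lemma does not use minimality.

\begin{Lemma}\label{lem:rigid}
There is an absolute constant $a>0$ with the following property. Let $\ell\ge1$ and let $(u,b)$ be balanced in $B_{\ell+10}$, with $\mu_{u,b}(B_{\ell+10})\le\eta$. Then, for some lamellar $\bar u$,
\[
\int_{B_\ell}|u-\bar u|\le C\ell^5\eta^a .
\]
\end{Lemma}

\begin{proof}
We may assume that $\eta$ is close to zero. We call a quantity \emph{small} if it is at most $C\eta^a$ for some absolute $a>0$, which will change a bounded number of times. We say that $u$ is \emph{flat at $(x,\nu)$} if
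\[
\int_{B_1}|u(x+y)-\sgn(y\cdot\nu)|\,dy\le\sigma
\]
for a small $\sigma$. We always take $\sigma\ge\eta^{1/2}$, and we put $\tau=\sigma^{1/4}$.

A point of the reduced boundary is \emph{good} if $1-X_u\cdot\nu\le\eta^{1/2}$ there. The weight in \eqref{flat} is at least $c\eta^{1/3}$ outside a subset of $B_1$ of volume $C\eta^{1/6}$. Hence $u$ is flat at good points. The other points have area at most $\eta^{1/2}$. By the relative isoperimetric inequality, on a ball without good points, $u$ is constant up to a set of volume $C\eta^{3/4}$.

\emph{Step 1. If $u$ is flat at $(x,\nu)$, then it is flat at $(y,\nu)$ whenever $y-x\perp\nu$ and $|y-x|\le1/2$.}
Both phases have volume at least $c\tau^3$ in $B_\tau(y)$, so this ball contains a good point $x'$, with normal $\nu'$. The half-spaces attached to $(x,\nu)$ and $(x',\nu')$ agree in $B_{1/4}(y)$ up to a small volume. Thus $|\nu-\nu'|$ is small, and the claim follows.

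\emph{Step 2. If $u$ is flat at $(x,\nu)$, then it is flat at $(x\pm\nu,-\nu)$.}
By symmetry, we take $x=0$ and the sign $+$. Let $\zeta$ be supported in $B_\tau((\frac12+\tau)\nu)$, with
\[
\int\zeta=1,\qquad\|\zeta\|_{L^2}\le C\tau^{-3/2},\qquad\|\zeta\|_{H^1}\le C\tau^{-5/2}.
\]
Then $\sC\zeta$ is supported in $B'=\{|y|^2\le(1+2\tau)\,y\cdot\nu\}$, and $B'\setminus B_1\subset B_{2\sqrt\tau}(\nu)$.

Suppose that $B_{2\sqrt\tau}(\nu)$ contains no good point. Then $u$ is almost constant there. The constant is $1$, because this ball meets $B_1\cap\{y\cdot\nu>0\}$ in a volume much larger than $\sigma$. So $u=1$ in $B'$ up to a volume $C\sigma$, and
\[
c_0=\int\sC\zeta\le\int b\cdot\sD\zeta+C\sigma^{1/2}\tau^{-3/2}\le C\sigma^{3/8}+C\sigma^{1/8}.
\]
This is impossible. Hence there is a good point in $B_{2\sqrt\tau}(\nu)$, and $u$ is flat at $(\nu,\nu')$ for some $\nu'$. The set $B_1\cap B_1(\nu)\cap\{(y-\nu)\cdot\nu'<0\}$ then has small volume. This volume is at least $c|\nu+\nu'|^4$, which proves the claim.

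\emph{Step 3.} Testing $\sD^*b=\sC u$ as above with a fixed $\zeta$ supported in $B_{1/2}$, we find a good point in $B_1$. It determines a lamellar $\bar u_0$. After a bounded number of applications of Steps 1 and 2, $u$ is flat, with the orientation of $\bar u_0$, at all points of the interfaces of $\bar u_0$ in $B_4$. Boundedly many unit balls centered at such points cover $B_3$. Thus $\int_{B_3}|u-\bar u_0|\le\sigma$ for a small $\sigma$, and we have only used the excess in $B_{10}$.

In the same way, we get a lamellar $\bar u_x$ on $B_3(x)$ for each $x\in B_\ell$. If $|x-x'|\le1$, then $\bar u_x$ and $\bar u_{x'}$ are $2\sigma$-close in $L^1(B_2(x))$. They can therefore be written as $s(A)$ and $s(A')$, with affine functions such that $|A-A'|\le C\sigma$ on $B_2(x)$. It follows that $\int_{B_\ell}|\bar u_x-\bar u_{x'}|\le C\ell^4\sigma$, with at most $C\ell\sigma$ on each unit ball. We join $0$ to $x$ by at most $\ell+1$ such steps and sum over $C\ell^3$ unit balls.
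\end{proof}

\subsection{Restoring the balance}
We fix a large integer $\lambda$, to be chosen in Lemma \ref{lem:repair} in terms of $\kappa$ and $M$. The \emph{cells} are the cubes $q=\lambda(j+[0,1)^3)$, $j\in\Z^3$. We let $q^\circ$ and $q^*$ be the concentric cubes of sides $\lambda-6$ and $3\lambda$. We let $\zeta_q$ be the convolution of $1_q$ with a fixed mollifier supported in $B_1$, so that $\sum_q\zeta_q=1$.

The \emph{distortion} of a measurable $u$ on a convex set is the infimum of the $\e\le1$ such that, on this set,
\begin{equation}\label{dist}
u=s(\Phi),\qquad|\n\Phi-n|\le\e\quad\textrm{a.e.},
\end{equation}
for some Lipschitz $\Phi$ and some constant unit vector $n$. It equals $1$ if there is no such $\e$. We denote by $\e_q(u)$ the distortion on $q^*$, and by $\e_u(x)$ the distortion on $B_\rho(x)$, where $\rho=4\lambda$. Then $\e_q(u)\le\e_u(x)$ for $x\in q$.

\begin{Lemma}\label{lem:smooth}
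If \eqref{dist} holds on $q^*$ with $\e\le1/10$, then
\[
P_u(\bar q)\le C,\qquad\alpha_u(q)\le C\e^2,\qquad\|\zeta_q\,\sC u\|_{H^{-1}}\le C\e .
\]
\end{Lemma}

\begin{proof}
The interfaces are boundedly many graphs over $n^\perp$, with slope at most $2\e$. The integrand in \eqref{flat} vanishes unless $|y\cdot\nu|\le C\e|y|$ or $|y\cdot\nu|\ge1-C\e$. Each of these two regions contributes at most $C\e^2$.

Next, $u$ differs in $q^*$ from a lamellar $\bar u$ only inside boundedly many slabs of width $C\e$. The trace inequality on planes gives $\|(u-\bar u)1_{q^*}\|_{H^{-1}}\le C\e$. We conclude because $\sC\bar u=0$.
\end{proof}

For a cell $q$, we define its \emph{cost} by $c_q=\e_q(u)^2$ if $b=0$ on $q^*$ and this is smaller than the next expression, and otherwise by
\[
c_q=\Big(\inf_{\bar u\textrm{ lamellar}}\int_{q^*}|u-\bar u|+\int_{q^*}|b|^2\Big)^{1/6}.
\]

\begin{Lemma}\label{lem:repair}
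Suppose that $\|b\|_{L^2(K)}\le M_1$ on unit cubes, and that $\lambda\ge\lambda_0(\kappa,M_1)$. Let $J$ be a finite family of cells, with $P_u(q)\le M_2$ for $q\in J$. Then there exists $(u',b')$, with $u'=u$ outside $\bigcup_Jq^\circ$ and $b'=b$ outside $\bigcup_Jq^*$, such that
\[
\sC u'-\sD^*b'=\zeta\,(\sC u-\sD^*b),\qquad b_4'=\zeta b_4,\qquad\textrm{where }\zeta=1-\sum_{q\in J}\zeta_q .
\]
Moreover, for every union of cells $A$,
\[
\mu_{u',b'}(A)\le2\mu_{u,b}(A)+C\sum_{q\in J}c_q,
\]
with $C=C(\kappa,\lambda,M_1,M_2)$.
\end{Lemma}

\begin{proof}
Let $f=\sC u+\dv\hat b$ and let $m_q=\langle f,\zeta_q\rangle$ be the charge of $q$. We have
\[
m_q=c_0\int_{q^\circ}u+O\big((1+M_1)\lambda^2\big).
\]
We choose $\lambda$ so large that the error is at most $c_0|q^\circ|/2$. For each $q\in J$, we shall change $u$ by a function $w_q$, supported in $q^\circ$, such that $c_0\int w_q=-m_q$. This affects $\alpha_u$ only in $q$. We may assume that $m_q>0$. There are two constructions.

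\emph{General case.} Let $\xi$ be the quantity in parentheses in the definition of $c_q$. Then $\xi\le C$ and $m_q+\|\zeta_qf\|_{H^{-1}}\le C\xi^{1/2}$. By the choice of $\lambda$, the set $\{u=1\}$ fills at least a quarter of $q^\circ$, and setting $u=-1$ on $q^\circ$ makes the charge negative.

If $m_q\le c_0|q^\circ|/2$, we divide $q^\circ$ into equal cubes of volume between $2m_q/c_0$ and $16m_q/c_0$. The set $\{u=1\}$ fills a quarter of one of them, and setting $u=-1$ there already makes the charge nonpositive. By continuity, in all cases we can cancel the charge by setting $u=-1$ on a cube of volume at most $Cm_q$. Then $\|w_q\|_{L^2}^2\le Cm_q$. By \eqref{Xstab}, $\alpha_u(q)$ increases by at most $Cm_q^{1/3}\le C\xi^{1/6}$.

\emph{Case of small distortion.} Suppose that $b=0$ and that \eqref{dist} holds on $q^*$, with $\e$ below a small constant $\e_0$. (If $\e_q\ge\e_0$, the general construction costs at most $C\le C'\e_q^2$.) Lemma \ref{lem:smooth} gives $m_q+\|\zeta_qf\|_{H^{-1}}\le C\e$. Let $x_0$ be a point of the interface near the center of $q$. Let $\psi\ge0$ be a cutoff function supported in $B_{1/4}(x_0)$ and equal to $1$ on $B_{1/8}(x_0)$.

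For small $|t|$, the integral $\int_qs(\Phi+t\psi)$ is continuous and monotone in $t$, and it differs from $\int_qu$ by at least $c|t|$. So we cancel the charge with $|t|\le C\e$. By Lemma \ref{lem:smooth} and its proof, the new pattern has $\alpha(q)\le C\e^2$, and $\|w_q\|_{H^{-1}}\le C\e$.

In both cases, $f_q=\zeta_qf+\sC w_q$ is supported within distance $1$ of $q$, has mean zero, and satisfies $\|f_q\|_{H^{-1}}^2\le Cc_q$. Solving a Neumann problem in $q^*$, we write $f_q=-\dv b_q$, with $b_q$ supported in $q^*$ and $\|b_q\|_{L^2}^2\le Cc_q$. It remains to take $u'=u+\sum w_q$, $\hat b'=\hat b+\sum b_q$ and $b_4'=\zeta b_4$.
\end{proof}

\section{Joining lamellae}

In this section we join lamellar patterns with a total squared distortion which is much smaller than the area of the junction.

\subsection{Symmetric walls}

\begin{Lemma}\label{lem:discs}
There exist $p\in(1,2)$ and disjoint open discs of radii $r_i$, which cover the unit square up to a null set, such that $\sum r_i^p<\infty$.
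\end{Lemma}

\begin{proof}
We remove the inscribed disc and split the rest into maximal dyadic squares. At most $C2^j$ of them have side $2^{-j}$. The sum of the $p$-th powers of their sides is thus continuous in $p>1$. It equals $1-\pi/4$ for $p=2$, so it is less than $1$ for some $p<2$. We repeat the construction in each square and sum a geometric series.
\end{proof}

\begin{Lemma}\label{lem:wall}
Let $\delta_1=(2-p)/60$. Let $A_1,A_2$ be affine functions with distinct unit gradients, and let $t$ be large. There is a Lipschitz function $\Phi$, equal to $\max(A_1,A_2)$ at distance larger than $t$ from $\{A_1=A_2\}$, such that $u=s(\Phi)$ satisfies
\[
\int_B\e_u^2\le Ct^{2-\delta_1}\qquad\textrm{for every ball $B$ of radius $t$.}
\]
The constants do not depend on $A_1,A_2$.
\end{Lemma}

\begin{proof}
In suitable coordinates, $\max(A_1,A_2)=ax_1+\sigma|x_3|+c$, with $a\ge0$, $\sigma>0$ and $a^2+\sigma^2=1$. Let $r=t^{1/3}$. If $\sigma\le r^{(p-2)/40}$, we take $\Phi=\max(A_1,A_2)$. Then $\e_u\le2\sigma$, and $\e_u=0$ for $|x_3|>\rho$, which is enough. We now assume that $\sigma>r^{(p-2)/40}$.

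\emph{Step 1. The model $|y_3|$.} We tile $\R^2$ by squares of side $r$, pack each of them by Lemma \ref{lem:discs}, and keep only the discs of radius $r_i\ge1$. Let $F$ be the complement of these discs. In each square,
\begin{equation}\label{pack}
|F|+\sum r_i\le Cr^p .
\end{equation}
For $y=(y',y_3)$, we put
\[
d=\dist(y',F),\qquad\Psi_0=\sqrt{d^2+y_3^2},\qquad\Psi=|y_3|+\chi(|y_3|/t)\,(\Psi_0-|y_3|).
\]
Here $0\le\chi\le1$ is smooth, $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Then $|\n\Psi_0|=1$, $|\de_1\Psi|\le1$ and $|\n\Psi|\le2$ almost everywhere. For $1\le\Lambda\le r$, let
\[
\omega(y)=\inf_{|n|=1}\|\n\Psi-n\|_{L^\infty(B_\Lambda(y))}.
\]
We claim that, for each square $S$ of the tiling,
\begin{equation}\label{omega}
\int_{S\times\R}\omega^2\le C\Lambda^3r^p\log r .
\end{equation}

We have $|\n\Psi_0-\sgn(y_3)e_3|\le2d/|y_3|$. Hence $\omega\le Cr/t$ for $|y_3|\ge t/4$, while $\omega=0$ for $|y_3|\ge2t$. This region contributes at most $Cr^4/t=Cr$.

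For $|y_3|<t/4$ we have $\Psi=\Psi_0$ on $B_\Lambda(y)$. In a disc, let $\varrho$ be the distance to the center and let $d_0=\min(d,\varrho)$. On $F$, let $d_0=0$. If $d_0\le2\Lambda$, we use $\omega\le C\min(1,(d+\Lambda)/|y_3|)$, which gives
\[
\int\omega^2dy_3\le C(d+\Lambda).
\]
If $d_0>2\Lambda$, then $\Psi_0$ is smooth in $B_\Lambda(y)$, and $|\n^2\Psi_0|\le Cd/(d_0\Psi_0)$. The quantities $d,d_0,\Psi_0$ vary by bounded factors in this ball, so that
\[
\int\omega^2dy_3\le C\Lambda^2\frac d{d_0^2}\le C\Lambda^2\Big(\frac1d+\frac{r_i}{\varrho^2}\Big).
\]
Integrating in $y'$, we see that $F$ contributes at most $C\Lambda|F|$, and each disc at most $C\Lambda^3r_i\log r$. Now \eqref{omega} follows from \eqref{pack}.

\emph{Step 2. A Lorentz transformation of the graph.} We define
\[
\Theta(y)=\Big(\frac{y_1+a\Psi(y)}\sigma,\,y_2,\,y_3\Big),\qquad\Phi(\Theta(y))=\frac{\Psi(y)+ay_1}\sigma+c .
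\]
Since $1+a\,\de_1\Psi\ge1-a\ge\sigma^2/2$, the map $\Theta$ is a bi-Lipschitz bijection. Its Jacobian is at most $2/\sigma$, and $\Theta^{-1}$ is $C\sigma^{-2}$-Lipschitz. Where $\Psi=|y_3|$, we find $\Phi=ax_1+\sigma|x_3|+c$. The chain rule gives
\[
\n\Phi\circ\Theta=\mathcal A(\n\Psi),\qquad\mathcal A(z)=\frac{(z_1+a,\ \sigma z_2,\ \sigma z_3)}{1+az_1}.
\]
The map $\mathcal A$ preserves the unit sphere, and it is $C\sigma^{-4}$-Lipschitz on $\{|z|\le2,\ |z_1|\le1\}$. With $\Lambda=C\rho\sigma^{-2}\le r$, we get $\e_u\circ\Theta\le C\sigma^{-4}\omega$. The set $\Theta^{-1}(B)$ lies over at most $C\sigma^{-4}t^2/r^2$ squares. By \eqref{omega},
\[
\int_B\e_u^2\le C\sigma^{-19}t^2r^{p-2}\log r\le Ct^2r^{(p-2)/2}\le Ct^{2-\delta_1}.\qedhere
\]
\end{proof}

\subsection{Arbitrary junctions}
We put $\delta_0=\delta_1/15$. From now on $\ell$ is a large multiple of $\lambda$, and $T=\ell^{1/4}$. The next proof uses that $s$ is even, so that the layers have no orientation and can be folded.

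\begin{Lemma}\label{lem:join}
Let $u_-,u_+$ be any two lamellar patterns. There exists $u:\R^3\to\{\pm1\}$, with $u=u_-$ for $x_3<0$ and $u=u_+$ for $x_3>T$, such that
\[
\int_B\e_u^2\le C\ell^{2-\delta_0}\qquad\textrm{for every ball $B$ of radius $\ell$.}
\]
\end{Lemma}

\begin{proof}
Let $t=\ell^{1/15}$ and $m=\lceil t^3\rceil$, so that $m\ll T$. It suffices to join $u_-$ to $s(x_3)$ within the slab $|x_3|\le2m$. Indeed, we can then use one such junction and the mirror image of another, translated vertically by even integers.

After a rotation about $e_3$, we have $u_-=s(n\cdot x+c)$, with $n=(\sin\vartheta,0,\cos\vartheta)$, $\vartheta\in[0,\pi/2]$ and $c\in(0,2]$. Let
\[
\phi(x)=\dist(n\cdot x+c,\,2m\Z),\qquad u_0=s(\max(\phi,x_3)),\qquad W=\{\phi=x_3\}.
\]
Then $s(\phi)=u_-$ and $0\le\phi\le m$. So $W$ lies in $\{0\le x_3\le m\}$, and $u_0$ equals $u_-$ below $W$ and $s(x_3)$ above $W$.

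If $\vartheta=0$, then $W$ is the plane $x_3=m-c/2$. Otherwise $W$ is made of strips parallel to $e_2$, each of which joins the heights $0$ and $m$. Their normals are alternately $n-e_3$ and $n+e_3$, and these two vectors are orthogonal. Thus $W$ is a right-angled staircase whose steps have width at least $m$. Near a step and away from the corner lines, we have $u_0=s(\max(A,x_3))$, where $A$ is the affine expression of $\phi$ on that step.

At the points within distance $t$ of a step, and at distance larger than $10t$ from the corner lines, we replace $u_0$ by the pattern of Lemma \ref{lem:wall}. This defines $u$. The $2t$-neighborhood of $W$ in $B$ is covered by $C(\ell/t)^2$ balls of radius $t$. At most $C\ell/m$ corner lines come near $B$, and within distance $11t$ of them we use $\e_u\le1$. Therefore
\[
\int_B\e_u^2\le C\ell^2t^{-\delta_1}+C\ell^2t^2/m\le C\ell^{2-\delta_0}.\qedhere
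\]
\end{proof}

\begin{Proposition}\label{prop:fill}
Let $A$ be a finite union of cubes of the grid $\ell\Z^3$. Let a lamellar pattern $u_S$ be given for each square $S$ of $\de A$. Then there exists $u\in BV(A;\{\pm1\})$, with perimeter at most $C$ in each cell, such that
\[
\sum_{q^*\subset A}\e_q(u)^2\le C\,|\de A|\,\ell^{-\delta_0},
\]
and $u=u_S$ at the points of $A$ within distance $T/2$ of $S$ and at distance larger than $5T$ from the edges of $S$.
\end{Proposition}

\begin{proof}
We start from $s(x_3)$ in $A$. Under each square $S$, we put $u_S$ down to depth $T$, followed by the junction of Lemma \ref{lem:join} from $u_S$ to $s(x_3)$ between the depths $T$ and $2T$. These prescriptions can conflict only within distance $4T$ of the edges of the squares, and there we put $u=1$. Each square then contributes at most $C\ell^{2-\delta_0}+CT^2\ell\le C\ell^{2-\delta_0}$ to the sum.

Finally, we set $u=1$ on every cell with $q^*\subset A$ and $\e_q\ge1/10$. This multiplies the sum by at most a constant, and it does not affect the regions where $u=u_S$ is required. The perimeter bound now follows from Lemma \ref{lem:smooth}.
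\end{proof}

\section{Minimizers and proof of Theorem \ref{th:local}}

We write $Q_r=(-r,r)^3$.

\begin{Proposition}\label{prop:decay}
There is an absolute constant $\delta>0$ such that the following holds for large $R$. If $(u,v)$ is a minimizer in $Q_{3R}$ with $|\sD v|\le M$, and $b=\sC\sD v$, then
\[
\mu_{u,b}(Q_{R/2})\le C(\kappa,M)\,R^{2-\delta}.
\]
\end{Proposition}

\begin{proof}
Let $\mu=\mu_{u,b}$, $F_k=\mu(Q_{k\ell})$ and $\Delta_k=F_{k+2}-F_{k-2}$. With $a$ from Lemma \ref{lem:rigid}, we put $N_0=\max(6,11/a)$ and $\eta=\ell^{-N_0}$. We take $\ell$ comparable to $R^{1/(N_0+4)}$. We claim that, for $R\le r=k\ell\le2R$,
\begin{equation}\label{hole}
F_k\le CR^2\ell^{-\delta_0}+C\ell^{N_0+2}\Delta_k .
\end{equation}

\emph{Step 1. The competitor.} We divide $\de Q_r$ into squares $S$ of side $\ell$, with centers $x_S$. We call $S$ \emph{good} if $\mu(B_{\ell+10}(x_S))\le\eta$. At most $C\Delta_k/\eta$ squares are not good. For a good square, Lemma \ref{lem:rigid} gives a lamellar $u_S$ with
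\begin{equation}\label{goodS}
\int_{B_\ell(x_S)}|u-u_S|\le C\ell^{-6}.
\end{equation}
For the other squares we choose $u_S$ arbitrarily.

Let $\tilde u$ be equal to $u$ outside $Q_{r-\tau}$, and to the pattern of Proposition \ref{prop:fill} for $A=Q_r$ inside. Here $\tau\in(0,1)$ is chosen below. Let $\tilde b=b\,1_{\R^3\setminus Q_r}$. By Lemma \ref{lem:comp}(i), the hypotheses of Lemma \ref{lem:repair} hold. We apply it to $(\tilde u,\tilde b)$, with $J$ the family of cells of $Q_{r+\lambda}$. Since $\sC\tilde u-\sD^*\tilde b$ vanishes outside $Q_{r+1}$, the resulting pair is balanced. Lemma \ref{lem:comp}(ii) then gives
\begin{equation}\label{compare}
F_k\le2\sum_q\mu_{\tilde u,\tilde b}(q)+C\sum_{q\in J}c_q,
\end{equation}
where the first sum runs over the cells of $Q_{r+3\lambda}$.

\emph{Step 2. Its excess.} A cell of $Q_{r-2\lambda}$ contributes at most $C\e_q(\tilde u)^2$ to \eqref{compare}, by Lemma \ref{lem:smooth} and the perimeter bound. By Proposition \ref{prop:fill}, these contributions add up to at most $CR^2\ell^{-\delta_0}$.

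Among the remaining cells, at most $CR^2T/\ell+C\ell^2\Delta_k/\eta$ are within distance $6T$ of an edge of a square, or are nearest to a square which is not good. Each of them contributes at most $C$.

For any other cell $q$, there is a good square $S$ such that $\tilde u$ equals $u$ or $u_S$ at each point of $q^*$. By \eqref{goodS}, $c_q\le C/\ell$. We use \eqref{Xstab} to compare $X_{\tilde u}$ with $X_u$ outside $Q_{r-\tau}$, and with $X_{u_S}$ inside. For almost every $\tau$, this gives
\[
\mu_{\tilde u,\tilde b}(q)\le\mu(q)+C\ell^{-2}+\int_{q\cap\de Q_{r-\tau}}|u-u_S| .
\]
By Fubini's theorem and \eqref{goodS}, we can choose $\tau$ so that the last integrals add up to at most $CR^2\ell^{-6}$. These cells thus contribute at most $2\Delta_k+CR^2/\ell$, and \eqref{hole} follows.

\emph{Step 3. Iteration.} Suppose that $\mu(Q_{R/2})$ exceeds twice the first term on the right of \eqref{hole}. Then, for all the above $k$,
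\[
F_{k+2}\ge(1+c\,\ell^{-N_0-2})F_{k-2}.
\]
We can iterate this at least $cR/\ell\ge c\ell^{N_0+3}$ times, and we obtain $\mu(Q_{5R/2})\ge e^{c\ell}$. On the other hand, $\mu(Q_{5R/2})\le CR^3$ by Lemma \ref{lem:comp}(i). This is a contradiction for large $R$. The proposition follows, with $\delta=\delta_0/(N_0+4)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:local} (completed)}
We may assume that $R$ is large compared with $r$. We cover $B_{3R/2}$ by boundedly many cubes to which Proposition \ref{prop:decay} applies, and we get $\mu_{u,b}(B_{3R/2})\le CR^{2-\delta}$. By Lemma \ref{lem:rigid},
\begin{equation}\label{defect}
\mu_{u,b}(B_{r+10}(x))\ge c(r,\eta)>0\qquad\textrm{for every }x\in\cD_{r,\eta}(u).
\end{equation}
It remains to integrate this over $\cD_{r,\eta}(u)\cap B_R$. \qed

\section{Large containers and proof of Theorem \ref{th:container}}

Let $U=L\cO$ and let $d$ be the signed distance to $\de U$, positive in $U$. For a function $f$ on $U$, we now denote by $\tilde f$ its even extension along the normals of $\de U$. We define $\sC_U$ and $\sN_U$ as $\sC$ and $\sN$, but with the Neumann Laplacian of $U$. By finite speed of propagation, $\sC_Uu=\sC u$ and $\sN_Uu=\sN u$ in $\{d>1\}$. Near the boundary we use the next lemma, whose proof is given in Section \ref{s:app}.

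\begin{Lemma}\label{lem:bdry}
Let $u:U\to\{\pm1\}$, $x\in\de U$ and $B=B_{10\lambda}(x)$. Then
\[
|X_{\tilde u}(x)\cdot\n d(x)|+\|\sN_Uu-\sN\tilde u\|_{L^2(U\cap B)}\le C/L .
\]
Moreover, for every $\xi\in H^1(U)$ which vanishes outside $B$,
\[
\Big|2\int_U\xi\,\sC_Uu-\int_{\R^3}\tilde\xi\,\sC\tilde u\Big|\le\frac CL\|\xi\|_{H^1(U)}.
\]
\end{Lemma}

\subsection{The lower bound}
Let $u$ have mean zero, let $v$ be its potential and let $b=\sD\sC_Uv$. By the definition of $\sN_U$,
\[
\int_U|\sD v|^2=\langle u,\sN_Uu\rangle+\int_U|b|^2.
\]
We integrate \eqref{ident} for $\tilde u$ over $U$ and apply Lemma \ref{lem:bdry}. This yields, uniformly in $u$,
\begin{equation}\label{global}
\cE_U(u)=e_0|U|+\alpha_{\tilde u}(U)+g\int_U|b|^2+O(L).
\end{equation}
The lower bound in Theorem \ref{th:container} follows. The pair $(u,b)$ is balanced in $\{d>1\}$. So the statement on defects follows from \eqref{global} and \eqref{defect}, once the upper bound is proved.

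\subsection{Proof of Theorem \ref{th:container} (completed)}
Let $\ell$ be comparable to $L^{1/4}$. Let $A$ be the union of the cubes of the grid $\ell\Z^3$ contained in $\{d\ge\ell\}$. Then $U\setminus A\subset\{d\le3\ell\}$ and $|\de A|\le CL^2$. For each square $S$ of $\de A$, let $d_S$ be the linearization of $d$ at the center of $S$.

We define $u_0=s(d)$ in $U\setminus A$, and we fill $A$ by Proposition \ref{prop:fill} with $u_S=s(d_S)$. In the layer of depth $1$ under $S$, at distance larger than $5T$ from its edges, we replace $d_S$ by the linear interpolation in depth between $d$ and $d_S$. Since $|\n^2d|\le C/L$, this creates a distortion at most $C\ell^2/L$. Near $\de U$ we have $\tilde u_0=s(d)$, with distortion at most $C/L$. Summing over the cells which meet $U$, we obtain
\[
\sum_q\e_q(\tilde u_0)^2\le C\big(L^2\ell^{-\delta_0}+\ell^4\big)\le CL^{2-\delta},\qquad\delta=\delta_0/4 .
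\]

We apply Lemma \ref{lem:repair} to $(\tilde u_0,0)$, with $J$ the family of cells contained in $\{d\ge3\lambda\}$. We get $(u',b')$, with $b'_4=0$, with $b'$ supported in $\{d\ge\lambda\}$, and with excess at most $CL^{2-\delta}$ in $U$. Moreover
\[
\sC_Uu'-\sD^*b'=\zeta\,\sC_Uu_0,
\]
and $\zeta=0$ in $\{d>5\lambda\}$. Let $V=\{0<d<10\lambda\}$. We use Lemmas \ref{lem:bdry} and \ref{lem:smooth} on each piece of a partition of unity with $CL^2$ elements. By the Cauchy--Schwarz inequality,
\begin{equation}\label{resid}
\Big|\int_U\xi\,\sC_Uu'-\int_U\hat b'\cdot\n\xi\Big|\le C\|\xi\|_{H^1(V)}\qquad\textrm{for all }\xi\in H^1(U).
\end{equation}

Taking $\xi=1$ gives $|\int_Uu'|\le CL$. We can therefore obtain a pattern $u$ with mean zero by moving the first interface $\{d=\frac12\}$ of $u'$ by a distance $O(1/L)$. The distortion near $\de U$ is still $O(1/L)$, so that $\alpha_{\tilde u}(U)\le CL^{2-\delta}$. By the trace inequality, $|\int_U\xi(u-u')|\le C\|\xi\|_{H^1(V)}$.

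If $\xi$ has mean zero, the rescaled trace and Poincar\'e inequalities give
\[
\|\xi\|_{H^1(V)}+\|\sC_U\xi\|_{H^1(V)}\le CL^{1/2}\|\n\xi\|_{L^2(U)}.
\]
With \eqref{resid}, the field $b$ associated with $u$ in \eqref{global} satisfies
\[
\|b\|_{L^2(U)}=\sup\Big\{\int_U\xi\,\sC_Uu\ :\ \int_U\xi=0,\ \|\sD\xi\|_{L^2(U)}\le1\Big\}\le\|b'\|_{L^2}+CL^{1/2}.
\]
Now \eqref{global} gives $\cE_U(u)\le e_0|U|+CL^{2-\delta}$. \qed

\subsection{Remark on single crystals}\label{ss:remark}
Let $u=s(n\cdot x+t)$ in $U$. On a part of $\de U$ of area at least $cL^2$, the angle between $n$ and the normal lies between $\pi/6$ and $\pi/3$. Near this part the interfaces of $\tilde u$ have corners, so \eqref{flat} gives $\alpha_{\tilde u}(U)\ge cL^2$. By \eqref{global}, no minimizer in a large smooth container is exactly lamellar.

\section{Twist grain boundaries and proof of Theorem \ref{th:twist}}

Let $\Gamma$ be the lattice generated by $\mathbf a_1\pm\mathbf a_2$, and let $\mathcal M=\R^3/\Gamma$. Let $\mathcal X$ be the set of $u\in BV_{loc}(\R^3;\{\pm1\})$ such that $u(\cdot+\mathbf a_i)=-u$ for $i=1,2$. The horizontal frequencies of such a function are
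\[
\pi\Big(j\cos\frac\theta2,\ j'\sin\frac\theta2\Big),\qquad j,j'\textrm{ odd}.
\]
They have length at least $\pi$, with equality only for $|j|=|j'|=1$. This has two consequences. First, the lamellar patterns in $\mathcal X$ are exactly those of $\cW_+\cup\cW_-$. Second, even for $\kappa=0$, each $u\in\mathcal X$ has a unique bounded potential $v$ with the same symmetry. It is given by a kernel which decays exponentially in $x_3$, and $|v|+|\sD v|\le C$.

We define $\mathcal F(u)=\mu_{u,\sC\sD v}(\mathcal M)$. Testing \eqref{ident} with cutoff functions of $x_3$, we see that $\mathcal F$ controls the perimeter locally and is lower semicontinuous in $L^1_{loc}$.

\subsection{Existence}
Let $d_*>0$ be the distance between $\cW_+$ and $\cW_-$ in $L^1(\mathcal M\cap\{0<x_3<1\})$. We say that $k\in\Z$ has \emph{type} $\pm$ if $u$ is within distance $d_*/3$ of $\cW_\pm$ in $L^1(\mathcal M\cap\{|x_3-k|<1\})$. Consecutive integers cannot have opposite types.

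If the excess is small in a fixed large slab around the height $k$, then $u$ is close to a lamellar pattern on several periods, by Lemma \ref{lem:rigid}. This pattern almost has the symmetry of $\mathcal X$, so by compactness it is close to $\cW_+\cup\cW_-$. Hence at most $C\mathcal F(u)$ integers have no type. Moreover, if $\mathcal F(u)<\infty$, then $u$ approaches one of the two families at each end.

Let $\mathcal X_0$ be the set of $u\in\mathcal X$ with $\mathcal F(u)<\infty$, with type $-$ near $-\infty$ and type $+$ near $+\infty$. It contains the pattern equal to $s(n_\pm\cdot x)$ for $\pm x_3>0$. Take a minimizing sequence for $\mathcal F$ in $\mathcal X_0$. Along a subsequence, the integers without type form a fixed number of clusters of bounded diameter, whose mutual distances diverge. Across one of these clusters the type changes from $-$ to $+$. We translate it to the origin and pass to the limit. The limit $u$ belongs to $\mathcal X_0$ and minimizes $\mathcal F$ there. This gives (i).

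Let $u'=u+w\in\mathcal X$, where $w$ has bounded height and potential $v_w$. By \eqref{ident} and the definition of $\sN$,
\[
0\le\mathcal F(u')-\mathcal F(u)=(P_{u'}-P_u)(\mathcal M)+g\int_{\mathcal M}(2v+v_w)\,w .
\]
The right hand side is the change of energy per period, which gives the first part of (iii). Since $\mathcal F(u)>0$, the excess of $u$ in $Q_R$ is at least $cR^2$ for large $R$. The second part of (iii) then follows from Proposition \ref{prop:decay}.

Since $v$ and $v_w$ are bounded, $\{u=1\}$ is an almost minimizer of the perimeter in small balls. By the regularity theory in \cite[Part III]{Maggi}, the interface is a $C^{1,\alpha}$ surface, and the convergence in (i) holds in the $C^1$ sense. The interface solves $H+4gv=0$, so it is of class $C^{2,\alpha}$ by Schauder estimates.

\subsection{Proof of Theorem \ref{th:twist} (completed)}
It remains to prove (ii). By the $C^1$ convergence, each phase has in $\mathcal M$ exactly one upper end and one lower end. The upper end contains a loop in the class $\mathbf a_1-\mathbf a_2$, and the lower end a loop in the class $\mathbf a_1+\mathbf a_2$. These classes generate $\Gamma$. So it suffices to show that the two ends of each phase lie in the same component, since that component then has a connected lift to $\R^3$.

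Let $U_\pm$ be the components of $\{u=\pm1\}$ in $\mathcal M$ which contain the upper ends. The translation by $\mathbf a_1$ exchanges them. Suppose that they do not contain the lower ends. Then $Y=\overline{U_+\cup U_-}$ is connected, contains the upper end of $\mathcal M$ and misses its lower end. Its boundary is a finite union of compact components of the interface.

One of them, $\Sigma$, meets a generic vertical line an odd number of times. It separates $\mathcal M$ into an upper and a lower side, and $Y$ lies in the closure of the upper side. The same holds for $\Sigma'=\Sigma+\mathbf a_1$. These two surfaces are different, hence disjoint, because they have opposite phases on their upper sides. Both are contained in $Y$, so each lies on the upper side of the other. Their lower sides are then disjoint. This is absurd, since both contain the lower end of $\mathcal M$. \qed

\section{Appendix: Proof of Lemma \ref{lem:bdry}}\label{s:app}

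Let $\mathcal R$ be the reflection along the normals of $\de U$. For bounded $y$, the map $y\mapsto\mathcal R(x+y)-x$ differs from the reflection in the tangent plane by $O(|y|^2/L)$, and the modulus of its Jacobian is $1+O(|y|/L)$. The kernel $Z(y)\cdot\n d(x)$ is odd under the flat reflection, and its gradient is $O(|y|^{-3})$. Changing variables in the part of the integral outside $U$, we get $|X_{\tilde u}(x)\cdot\n d(x)|\le C/L$.

Let $w_U$ solve $\de_t^2w_U-\Delta w_U=u$ in $U$, with Neumann conditions and zero initial data. Let $w$ solve the same problem in $\R^3$ with source $\tilde u\,1_{B'}$, where $B'=B_{20\lambda}(x)$. By \eqref{Nwave}, in $B_{15\lambda}(x)$ we have
\begin{equation}\label{waves}
\sN\tilde u=\int_0^1k(t)\,\de_tw(t)\,dt,\qquad\sC\tilde u=c_0\big(\tilde u+\Delta w(\tfrac12)\big).
\end{equation}
The same formulas express $\sN_Uu$ and $\sC_Uu$ in terms of $w_U$. The Fourier transform gives $\|w(t)\|_{H^2}+\|\de_t^2w(t)\|_{L^2}\le C$ for $t\le1$.

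The even extension $\tilde w_U$ is a finite energy solution of
\[
j\,\de_t^2\tilde w_U-\dv(\mathbb A\n\tilde w_U)=j\,\tilde u\qquad\textrm{in }B'.
\]
Here $j=1$ and $\mathbb A=I$ in $U$, while $j=|\det D\mathcal R|$ and $\mathbb A=j\,(D\mathcal R^TD\mathcal R)^{-1}$ outside $U$. Since $D\mathcal R$ is orthogonal on $\de U$, the functions $j-1$ and $\mathbb A-I$ are $O(1/L)$ in $W^{1,\infty}(B')$. Hence $z=\tilde w_U-w$ has zero initial data and satisfies
\[
j\,\de_t^2z-\dv(\mathbb A\n z)=(j-1)(\tilde u-\de_t^2w)+\dv\big((\mathbb A-I)\n w\big).
\]
The right hand side is $O(1/L)$ in $L^2(B')$. The local energy inequality gives
\[
\|\de_tz(t)\|_{L^2(B_{15\lambda}(x))}+\|\n z(t)\|_{L^2(B_{15\lambda}(x))}\le C/L\qquad\textrm{for }t\le1 .
\]
The estimate for $\sN_U$ now follows from \eqref{waves}. Finally,
\[
2\int_U\xi\,\sC_Uu=c_0\int\big(j\,\tilde u\,\tilde\xi-\mathbb A\n\tilde w_U(\tfrac12)\cdot\n\tilde\xi\big)=\int\tilde\xi\,\sC\tilde u+O(1/L)\,\|\xi\|_{H^1(U)},
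\]
which is the last estimate. \qed

\end{document}
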